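\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
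\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Second Homology of the Genus Three Torelli Group]
{The Second Rational Homology of the Torelli Group of a Genus Three Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The second homology of a group measures the relations needed to present it. For the Torelli group of a closed surface of genus three, Gaifullin recently proved that this homology is finitely generated and posed the problem of computing it.

We solve this problem over the rationals. The answer has dimension $1346$ and is a sum of five irreducible representations of $Sp(6,\bZ)$, three of them algebraic and two built from theta characteristics. As applications, we treat the once bordered surface, and we find the second cohomology, with coefficients in any symplectic local system, of the moduli space of genus three curves of any level.
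\end{abstract}

\maketitle

\section{Introduction}

In \cite{moritapenner}, Morita and Penner used homology marked fatgraphs to write down presentations of the Torelli groups, and in \cite{bene}, Bene obtained a more economical version in terms of chord slides. These presentations are infinite, and they do not say how many of their relations are really needed. The basic lower bound for this number comes from the second homology of the group.

Let $\cI_g$ be the Torelli group of a closed surface of genus $g$. Mess \cite{mess} showed that $\cI_2$ is free, and Johnson \cite{johnson3} computed $H_1(\cI_g)$ for $g\geq 3$. Much later, building on work of Hain \cite{hain97}, Minahan and Putman \cite{minahanputman} determined $H_2(\cI_g;\bQ)$ for $g\geq 6$. Gaifullin \cite{gaif1} then proved that for $k\leq g-2$ the group $H_k(\cI_g;\bZ)$ is finitely generated and is rationally an algebraic representation of $Sp(2g,\bZ)$.

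The group $H_2(\cI_3)$ lies outside this range. The homology of $\cI_3$ is infinitely generated in degrees three and four \cite{mess,hain02}, and the same was widely expected in degree two. In \cite{gaif2}, Gaifullin proved the opposite. He singled out the computation of $H_2(\cI_3)$, or at least of $H_2(\cI_3;\bQ)$, as the main remaining problem, and he asked for the minimal polynomial of a transvection on it.

In this paper, we show that
\[
H_2(\cI_3;\bQ)\cong V_{331}\oplus V_{21}\oplus V_{111}\oplus (V_{111}\otimes W_{35})\oplus (V_1\otimes W_{27}).
\]
Here $V_\lambda$ is the irreducible algebraic representation of highest weight $\lambda$, while $W_{35}$ and $W_{27}$ are the reduced permutation representations on the even and the odd theta characteristics. The first three summands are cubic relations in the Lie algebra of $\cI_3$. That this Lie algebra has cubic relations is due to Hain \cite{hain97,hain15}.

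The main work is to prove that nothing else occurs. A twisted second cohomology class on moduli space has residues along the divisors of curves with an elliptic tail. We show by a weight argument that these residues determine the class, and we use the Weierstrass divisor in genus two to show that they form an eigenvector, with eigenvalue $-2/5$, of an operator that averages over orthogonal symplectic planes. The problem thus becomes a spectral one, somewhat as in Garland's method \cite{garland}. There turn out to be four solutions, and we realize each of them by an explicit construction. The remaining summand $V_{111}$ does not come from moduli space and is accounted for separately.

Our proof uses two theorems from the preprint \cite{gaif2}, which we state as Theorem \ref{thm:gaif}. We do not compute the torsion of $H_2(\cI_3;\bZ)$, and we do not decide whether Torelli groups are finitely presented. Our result does show that a finite presentation of $\cI_3$ must have at least $1332$ more relations than generators.

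\section{The Torelli Group in Genus Three}

We first fix notation. Let $\Sigma$ be a closed oriented surface of genus three, $MC$ its mapping class group, and $H=H_1(\Sigma;\bZ)$ with intersection pairing $\langle\;,\;\rangle$. Put $\Gamma=Sp(H)$, so that $\cI=\cI_3$ is the kernel of $MC\ra\Gamma$, and let $\Gamma(\ell)$ be the principal congruence subgroup of level $\ell$. Homology and cohomology have rational coefficients unless others are indicated.

\subsection{Coefficients}

For a partition $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ of size $|\lambda|$, we let $V_\lambda$ be the corresponding irreducible algebraic representation of $Sp(6)$. The dimensions of $V_1$, $V_{111}$, $V_{21}$, and $V_{331}$ are $6$, $14$, $64$, and $616$. Let $\omega\in\Lambda^2H$ be the symplectic bivector. By \cite{johnson3}, the Johnson homomorphism identifies $H_1(\cI)$ with
\[
U=\Lambda^3V_1/(\omega\wedge V_1)\cong V_{111}.
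\]

A \emph{theta characteristic} is a quadratic refinement $q\colon H/2H\ra\bF_2$ of the intersection pairing. We put $\varepsilon(q)=(-1)^{\mathrm{Arf}(q)}$. The group $\Gamma$ acts $2$-transitively on the $36$ even and on the $28$ odd characteristics. The reduced permutation representations $W_{35}$ and $W_{27}$ are therefore absolutely irreducible.

By a \emph{simple module}, we shall mean a complex representation $E=V_\lambda\otimes W$ of $\Gamma$, with $W$ an irreducible representation of some $\Gamma/\Gamma(\ell)$. We call $E$ \emph{odd} if $-1\in\Gamma$ acts on it as $-1$. We need three standard facts.
\begin{itemize}
\item {\bf (rigidity)} The complexification of a finite dimensional $\bQ\Gamma$-module is a direct sum of simple modules \cite[Section 16]{bms}.
\item {\bf (first cohomology)} If $\Gamma'$ has finite index in $Sp(2g,\bZ)$ with $g\geq 2$, then $H^1(\Gamma';V_\lambda)=0$ for every $\lambda$ \cite{bms,margulis}.
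\item {\bf (second cohomology)} If $\Gamma'$ has finite index in $\Gamma$, then $H^2(\Gamma';V_\lambda)=0$ for $\lambda\neq 0$, and $H^2(\Gamma')=H^2(\Gamma)=\bQ$. This is Borel's theorem in the range given in \cite{tshishiku}.
\end{itemize}

\subsection{Torelli space}

Let $\cT$ be the Torelli space, a complex manifold which is a classifying space for $\cI$. The element $-1\in\Gamma$ acts on $\cT$ as an involution whose fixed set is the smooth divisor of hyperelliptic curves. We denote the complement of this divisor by $\cT^\circ$. The period map identifies $\cT/\{\pm1\}$ with the complement in Siegel space of the locus of products, which is a locally finite union of submanifolds of complex codimension two (see \cite{mess,hain02}).

\begin{lemma}\label{lem:parity}
The element $-1\in\Gamma$ acts on $H_2(\cI)$ as $-1$. Moreover, every class in $H^2(\cT^\circ)$ which is negated by $-1$ extends uniquely to $\cT$.
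\end{lemma}
\begin{proof}
The invariant part of $H_2(\cT)$ is the second homology of the quotient, which vanishes by general position. By the Thom isomorphism, $-1$ acts trivially on $H^*(\cT,\cT^\circ)$, so restriction to $\cT^\circ$ is an isomorphism on anti-invariant classes.
\end{proof}

A class $\xi\in H^2(MC;E)$ restricts to a $\Gamma$-equivariant map $H_2(\cI)\ra E$, which we again denote by $\xi$. Almost every equivariant map arises in this way.

\begin{lemma}\label{lem:lift}
For an odd simple module $E$, the map
\[
H^2(MC;E)\ra\Hom_\Gamma(H_2(\cI),E)
\]
is injective. It is bijective unless $E=V_{111}$, and in that case its cokernel has dimension at most one.
\end{lemma}
\begin{proof}
Consider the Hochschild--Serre spectral sequence. Its bottom row $H^*(\Gamma;E)$ is zero because $E$ is odd, and $H^1(\Gamma;U\otimes E)=0$. Thus the map is injective, and its cokernel embeds in $H^2(\Gamma;U\otimes E)$. By Borel's theorem applied to $\Gamma(\ell)$, this last group is isomorphic to $(U\otimes E)^\Gamma$.
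\end{proof}

\subsection{Handle cycles}

By a \emph{plane} we mean a unimodular rank two summand $P\subset H$. We write $\omega_P\in\Lambda^2P$ for its symplectic bivector, $\pr_P$ for the orthogonal projection onto it, and $\Lambda_P=Sp(P)\times Sp(P^\perp)$ for its stabilizer in $\Gamma$. Every plane is the homology of a one-holed torus in $\Sigma$, whose boundary $\delta$ is unique up to the action of $\cI$ \cite{johnsonconj}.

Collapsing this torus gives a closed surface of genus two with first homology $P^\perp$. Pushing the torus around that surface embeds the fundamental group of its unit tangent bundle in $\cI$, and the center of this subgroup is generated by the Dehn twist $T_\delta$. Recall that two commuting elements of a group define a class in its second homology, called their abelian cycle.

\begin{definition}
For $c\in P^\perp$, the \emph{handle cycle} $A(P,c)\in H_2(\cI)$ is the abelian cycle of $T_\delta$ and a push along a loop in the class $c$.
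\end{definition}

This class is linear in $c$, and $\gamma A(P,c)=A(\gamma P,\gamma c)$ for $\gamma\in\Gamma$. A push along a nonseparating simple loop is a bounding pair map, up to a power of $T_\delta$, and every bounding pair disjoint from $\delta$ arises in this way. So the handle cycles span the same space as the abelian cycles of type~2 in \cite{gaif2}. Those of type~1 are rationally trivial, as was first shown by Vladimirov (see \cite{gaif2}):

\begin{observation}\label{obs:twists}
The abelian cycle of the twists about two disjoint separating curves is zero in $H_2(\cI)$. Indeed, some hyperelliptic involution commutes with both twists, so the class equals its negative by Lemma \ref{lem:parity}.
\end{observation}

We can now state the rational form of the two results that we take from \cite[Theorem A and Section 1.5]{gaif2}.

\begin{theorem}[Gaifullin]\label{thm:gaif}
The space $H_2(\cI)$ is finite dimensional. For every transvection $t\in\Gamma$, the subspace $(t-1)^6H_2(\cI)$ lies in the span of the handle cycles.
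\end{theorem}

In particular, $H_2(\cI;\bC)$ is a finite sum of odd simple modules.

\section{Residues}

Throughout this section, $E=V_\lambda\otimes W$ is an odd simple module and $\xi\in H^2(MC;E)$. For each plane $P$, we have a $\Lambda_P$-equivariant linear map
\[
f_P\colon P^\perp\otimes\bC\ra E,\qquad f_P(c)=\xi(A(P,c)),
\]
and $f_{\gamma P}=\gamma f_P\gamma^{-1}$. Our aim is to show that these maps determine $\xi$ and to find an equation that they satisfy.

\subsection{Curves of compact type}

Choose a multiple $\ell$ of $4$ such that $\Gamma(\ell)$ acts trivially on $W$. Let $X$ be the moduli space of genus three curves of compact type with a level $\ell$ structure. It is a smooth quasi-projective variety, and $E$ defines a local system on it. The singular curves form a divisor with simple normal crossings. Its components $D_P$ are indexed by the planes modulo $\ell$, and a meridian of $D_P$ is the twist $T_\delta$.

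We have $D_P=Y_1\times\cC$. Here $Y_1$ is the modular curve of level $\ell$, which records the elliptic tail, and
\[
\pi\colon\cC\ra Y
\]
is the universal genus two curve of compact type and level $\ell$, which records the rest of the curve and the point of attachment. The base $Y$ is the quotient of the genus two Siegel space by the level $\ell$ subgroup of $Sp(P^\perp)$. Every fiber of $\pi$, smooth or not, has first homology $P^\perp$, and $E$ is constant on it.

\begin{lemma}\label{lem:residues}
There are classes $r_P\in H^1(D_P;E)$, permuted by $\Gamma$, with the following properties.
\begin{enumerate}
\item The restriction of $r_P$ to each fiber of $\pi$ is $f_P$.
\item The Gysin images of the $r_P$ in $H^3(X;E)$ add up to zero.
\item If all $f_P$ vanish, then $\xi$ extends to a class on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Leray spectral sequence for the inclusion of the smooth curves in $X$. Its term $E_2^{p,q}$ is the sum of the groups $H^p(\,\cdot\,;E)$ over the $q$-fold intersections of boundary components, and $d_2$ is given by Gysin maps. The image of $\xi$ in $E_2^{0,2}$ consists of its values on the cycles of Observation \ref{obs:twists}, so it is zero. Hence $\xi$ defines an element $(r_P)$ of the kernel of $d_2\colon E_2^{1,1}\ra E_2^{3,0}$, which is (2).

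The value of $r_P$ on a loop in a smooth fiber of $\pi$ is the value of $\xi$ on the torus of meridians over that loop, and this torus is a handle cycle. This gives (1) for the smooth fibers, and hence for all fibers, since $R^1\pi_*\bQ$ is a local system.

If $f_P=0$, then $r_P$ comes from $H^1(Y_1\times Y;E)$. The element $-1$ fixes $r_P$, but it acts on this group as $-1$ because it acts trivially on $Y_1\times Y$. Thus $r_P=0$, and (3) follows.
\end{proof}

\subsection{Handle cycles detect}

\begin{proposition}\label{prop:detect}
If $f_P=0$, then $\xi=0$.
\end{proposition}
\begin{proof}
Suppose that $\xi\neq0$ vanishes on all handle cycles. By Lemma \ref{lem:lift} and Theorem \ref{thm:gaif}, we have $(t-1)^6E=0$ for every transvection $t$. Since $t$ has finite order on $W$, it acts trivially there, so $E=V_\lambda$. The largest Jordan block of $t$ on $V_\lambda$ has size $\lambda_1+1$, so $\lambda_1\leq5$. Also, $|\lambda|$ is odd. We regard $V_\lambda$ as a variation of Hodge structure of weight $|\lambda|$ on the orbifold $\cM_3$ and use Saito's theory \cite{saito} to compute the weight of $\xi$ in two ways.

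We first claim that $\xi$ lies in a pure sub-Hodge structure of the odd weight $|\lambda|+2$. Let $S$ be the Satake compactification of the moduli space of principally polarized abelian threefolds of level $\ell$. Let $Z\subset S$ be the union of the boundary and the products of three elliptic curves, so that $\dim S=6$ and $\dim Z=3$. Let $X'\subset X$ be the preimage of $S\setminus Z$. The period map $\rho\colon X'\ra S\setminus Z$ is proper, and its fibers are finite except over a locus of codimension two, where they are curves. It is thus semismall, and $R\rho_*V_\lambda[6]$ is a pure perverse sheaf of weight $|\lambda|+6$.

Let $K$ be its intermediate extension to $S$. The costalk of $K$ along $Z$ lies in perverse degrees at least $1$, so $H^j_Z(S;K)=0$ for $j\leq-3$. Therefore $H^{-4}(S;K)$, which is pure of weight $|\lambda|+2$, maps onto $H^2(X';V_\lambda)$. The claim now follows from Lemma \ref{lem:residues}(3).

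To get a contradiction, we show that $H^2(\cM_3;V_\lambda)$ has only even weights. By Poincar\'e duality and Harer's computation of the virtual cohomological dimension \cite{harer}, the compactly supported cohomology of any rational local system vanishes in degrees less than $5$ on $\cM_3$, less than $n+2$ on $\cM_{2,n}$, and less than $n$ on $\cM_{1,n}$. Let $j\colon\cM_3\ra\overline{\cM}_3$ be the inclusion in the Deligne--Mumford compactification. By the first of these statements, $H^2(\cM_3;V_\lambda)$ is the second cohomology of the restriction of $Rj_*V_\lambda$ to the boundary. It is therefore built from subquotients of the groups
\[
H^p_c(\cM_G;R^qj_*V_\lambda),\qquad p+q=2,
\]
where $\cM_G$ runs over the boundary strata.

Each stratum is a finite quotient of a product of spaces $\cM_{g,n}$, one for each component of the stable curve. On this product, $R^qj_*V_\lambda$ is a subquotient of a sum of Tate twists of the limit mixed Hodge structure of $V_\lambda$. So its weight graded pieces are sums of Tate twists of external products of symplectic local systems, and a factor of genus one carries $\Sym^m$ of the standard system with $m\leq\lambda_1\leq5$. Since $p\leq2$, a stratum contributes only if all of its factors are of the form $\cM_{0,n}$, $\cM_{1,1}$, or $\cM_{1,2}$. The cohomology of $\cM_{0,n}$ is of Tate type. The contributions of the other two are built from Tate twists of $H^*_c(\cM_{1,1};\Sym^m)$ with $m\leq6$. These are of Tate type by the Eichler--Shimura isomorphism, as there are no cusp forms of weight less than $12$. All weights are thus even.
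\end{proof}

\subsection{The residue equation}

\begin{proposition}\label{prop:equation}
Let $H=P\oplus P'\oplus P''$ be an orthogonal splitting into planes. For every $\Lambda_P$-equivariant map $\eta\colon E\ra P^\perp\otimes\bC$, we have
\begin{equation}\label{eq:residue}
\tr(\eta f_P)=-5\,\tr(\eta f_{P'}\pr_{P''}),
\end{equation}
where both traces are taken on $P^\perp\otimes\bC$.
\end{proposition}
\begin{proof}
Fix the elliptic tail, so that $\cC$ becomes a subvariety of $D_P$. Let $h\in H^2(Y)$ be the first Chern class of the Hodge bundle, $\Delta\subset Y$ the divisor of singular curves, and $\psi\in H^2(\cC)$ the class of the relative dualizing sheaf. The normal bundle of $D_P$ has class $-\psi$ on $\cC$.

Over each component of $\Delta$ lie two divisors $N\subset\cC$, one for each elliptic component of the fiber. These are exactly the transverse intersections of $\cC$ with the other boundary divisors. More precisely, if $N$ is swept out by the component with homology $P''$, then $N\subset D_{P'}$, and we write $r_N$ for the restriction of $r_{P'}$ to $N$. Restricting Lemma \ref{lem:residues}(2) to $\cC$ gives
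\[
\psi\, r_P=\sum_N i_{N*}r_N\quad\text{in } H^3(\cC;E).
\]

We have $[\Delta]=5h$ by \cite{mumford}, and the divisor of Weierstrass points has class $3\psi-h-[\Delta]=3\psi-6h$ by \cite{eisenbudharris}. Since $\ell$ is even, this divisor is a union of six sections of $\pi$. The class $r_P$ restricts to zero on each of them, because $H^1(Y;E)=0$. Hence $(3\psi-6h)r_P=0$, and we obtain
\begin{equation}\label{eq:gysin}
2h\, r_P=\sum_N i_{N*}r_N.
\end{equation}

We next find $r_N$ on a fiber of $N\ra\pi(N)$. This fiber is an elliptic curve with homology $P''$, on which the tail $P$ is attached at a moving point and the tail $P'$ at a fixed point. After translating, we may equally keep the first point fixed and move the second in the opposite direction. So by Lemma \ref{lem:residues}(1), $r_N$ restricts on this fiber to $-f_{P'}|_{P''}$.

As $\pi$ has a section, there is a class $\nu\in H^1(\cC;P^\perp\otimes\bC)$ which restricts to the identity of $P^\perp$ on each fiber. If $F$ is a component of a fiber, with homology $L\subset P^\perp$, and $r\in H^1(F;E)=\Hom(L,E)$, then $\int_F\langle\eta r\cup\nu\rangle=\tr(\eta r\pr_L)$. We apply $\eta$ to \eqref{eq:gysin}, pair the result with $\nu$, and integrate along the fibers of $\pi$. The trace contributed by $N$ does not depend on $N$, since $\Lambda_P$ acts transitively on the planes in $P^\perp$. We get
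\[
2\tr(\eta f_P)\,h=-\tr(\eta f_{P'}\pr_{P''})\cdot2[\Delta]=-10\tr(\eta f_{P'}\pr_{P''})\,h.
\]
Finally, $h\neq0$, because $h$ is ample and $Y$ contains a complete curve.
\end{proof}

\section{Two Averaging Operators}

The subgroup $\Lambda_P\cap\Gamma(\ell)$ is Zariski dense in $Sp(2)\times Sp(4)$, so
\begin{equation}\label{eq:split}
\Hom_{\Lambda_P}(P^\perp,V_\lambda\otimes W)=\Hom_{Sp(2)\times Sp(4)}(P^\perp,V_\lambda)\otimes W^{\Lambda_P}.
\end{equation}
Accordingly, equation \eqref{eq:residue} splits into an algebraic and a finite factor. We study these in turn.

\subsection{The algebraic factor}

In this subsection we work over $\bC$ and let $P$ vary over all nondegenerate complex planes. By the branching law for $Sp(2)\times Sp(4)\subset Sp(6)$ (see \cite{wallachyacobi}), the first factor in \eqref{eq:split} has dimension one if
\[
\lambda=(k+1,k,0)\text{ with }k\geq0\qquad\text{or}\qquad\lambda=(k,k,1)\text{ with }k\geq1,
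\]
and it is zero otherwise. For such $\lambda$, let $g_P\colon P^\perp\ra V_\lambda$ be a nonzero $Sp(6,\bC)$-equivariant family of maps. Let $\bE$ denote the average over the splittings $P^\perp=P'\oplus P''$ in one orbit of a maximal compact subgroup of $Sp(P^\perp)$. This is the projection onto $Sp(P^\perp)$-invariants, so it is independent of the choices. By multiplicity one, there is a scalar $b_\lambda$ with
\[
2\,\bE\,[g_{P'}\pr_{P''}]=b_\lambda\, g_P.
\]

\begin{lemma}\label{lem:algebraic}
We have
\[
b_{(k+1,k,0)}=\frac{24\,(-1)^k}{(k+2)(k+3)(k+4)},\qquad
b_{(k,k,1)}=\frac{12\,(-1)^k}{(k+2)(k+3)}.
\]
\end{lemma}
\begin{proof}
By Frobenius reciprocity, the regular functions $F(P,c)$ which are linear in $c\in P^\perp$ contain each of these representations exactly once, as the matrix coefficients of $g_P(c)$. So $2\bE[F(P',\pr_{P''}c)]=b_\lambda F(P,c)$ for every such function $F$ which is a highest weight vector of weight $\lambda$.

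Let $a_i,b_i$ be a symplectic basis with dual basis $a_i^*,b_i^*$. The covectors
\[
e_1=a_1^*+a_2^*,\qquad e_2=b_1^*-b_2^*,\qquad e_3=a_3^*
\]
span a Lagrangian. Put $w(P)=(e_1\wedge e_2)(\omega_P)$ and $\alpha=e_1\wedge e_2\wedge e_3$. Then
\[
F_k=w(P)^k\,e_1(c)\qquad\text{and}\qquad G_k=w(P)^{k-1}\,\alpha(\omega_P\wedge c)
\]
are highest weight vectors of weights $(k+1,k,0)$ and $(k,k,1)$.

Let $P_i$ be the span of $a_i$ and $b_i$, and take $P=P_1$. Then $w(P)=1$, and $\alpha(\omega_P\wedge c)=a_3^*(c)$ for $c\in P^\perp$, so that $F_k(P,a_2)=G_k(P,a_3)=1$. Given $P'\subset P^\perp$, put $s=\frac12\tr(\pr_{P_2}\pr_{P'})$. We have
\[
w(P')=-s,\qquad a_2^*(\pr_{P''}a_2)=1-s,\qquad a_3^*(\pr_{P''}a_3)=s.
\]
Moreover, $\alpha(\omega_{P'}\wedge c)=-\alpha(\omega_P\wedge c)$ for $c\in P''$, because $\alpha$ vanishes on $\omega\wedge V_1$. It follows that
\[
b_{(k+1,k,0)}=2(-1)^k\,\bE[s^k(1-s)],\qquad b_{(k,k,1)}=2(-1)^k\,\bE[s^k].
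\]
Now view $P_2\oplus P_3$ as the quaternionic plane and $P'$ as a random quaternionic line. Then $s$ is the squared norm of the first quaternionic coordinate of a random point of $S^7$. It has density $6s(1-s)$ on $[0,1]$, and the formulas follow.
\end{proof}

\begin{observation}\label{obs:values}
We have $0<|b_\lambda|\leq1$. The value $1$ occurs only for $V_1$, the value $-1$ only for $V_{111}$, and the value $-2/5$ only for $V_{21}$ and $V_{331}$.
\end{observation}

\subsection{The finite factor}

Consider the functions $\varphi$ on the set of unimodular planes in $H/\ell H$, with the inner product given by the uniform probability measure. Let $(\sT\varphi)(P)$ be the average of $\varphi$ over the planes in $P^\perp$. This operator is self-adjoint and commutes with $\Gamma$. For prime $\ell$, the spectrum of the underlying graph is studied in \cite{piterman}. We need all $\ell$, and we give a direct argument.

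\begin{lemma}\label{lem:finite}
For even $\ell$, the only eigenvalues of $\sT$ of absolute value at least $2/5$ are $1$, $2/5$, and $-2/5$. Their eigenspaces are the constants, one copy of $W_{35}$, and one copy of $W_{27}$ respectively.
\end{lemma}
\begin{proof}
For a theta characteristic $q$, put
\[
\varphi_q(P)=\varepsilon(q|_P)=\tfrac12\sum_{v\in P/2P}(-1)^{q(v)}.
\]
The mean of $(-1)^q$ over the $15$ nonzero vectors of $P^\perp/2P^\perp$ is equal to $(4\varepsilon(q)\varphi_q(P)-1)/15$, and so
\[
\sT\varphi_q=\tfrac25+\tfrac25\,\varepsilon(q)\,\varphi_q.
\]
The $\varphi_q$ are not constant. Hence the differences of the even ones span a copy of $W_{35}$ with eigenvalue $2/5$, and those of the odd ones span a copy of $W_{27}$ with eigenvalue $-2/5$. Together with the constants, these two spaces span all the $\varphi_q$.

By the Chinese remainder theorem, $\sT$ is a tensor product over the primes dividing $\ell$. It therefore suffices to work over $R=\bZ/p^n$, where we may take $n\geq2$, and to prove that
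\begin{equation}\label{eq:gap}
|(\sT\varphi,\varphi)|\leq\tfrac7{20}\|\varphi\|^2
\end{equation}
for every real $\varphi$ which is orthogonal to the constants and, when $p=2$, to all $\varphi_q$.

Choose uniformly at random two orthogonal planes $P$, $P'$ and a primitive vector $c$ orthogonal to both. For $x\in P$, let $P_{c,x}=\{v+\langle v,x\rangle c: v\in P\}$. These are all the planes in $c^\perp$ with the same image in $c^\perp/c$ as $P$, and we let $\varphi_c(P)$ be the mean of $\varphi$ over them. Replacing $P$ and $P'$ independently by random planes of this kind does not change the distribution of the triple. By the Cauchy--Schwarz inequality,
\[
|(\sT\varphi,\varphi)|=|\bE[\varphi_c(P)\varphi_c(P')]|\leq\bE[\varphi_c(P)^2]=\bE[\varphi(P)\varphi(P_{c,x})].
\]

Write the random vector $x$ as $sa$, where $a$ is a random primitive vector of $P$ and $s$ is an independent power of $p$, divisible by $p^j$ with probability $p^{-2j}$ for $j\leq n$. The planes containing $a$ form a torsor for $a^\perp/a\cong R^4$, and $P_{c,x}$ is the translate of $P$ by $-sc$. If $\chi$ is a character of $R^4$ of order $p^j>1$, then
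\[
\bE[\chi(sc)]=p^{-2j}-\frac{p^{2-2j}-p^{-2j}}{p^4-1}=\frac{p^{2-2j}}{p^2+1}\leq\frac1{p^2+1}.
\]
Let $\sR\varphi$ be the function on lines (free summands of rank one) obtained by averaging $\varphi$ over the planes containing a given line. Fourier expansion on each torsor now gives
\begin{equation}\label{eq:radon}
|(\sT\varphi,\varphi)|\leq\frac{\|\varphi\|^2+p^2\|\sR\varphi\|^2}{p^2+1}.
\end{equation}

The operator $\sR\sR^*$ passes from a line $a$ to a random line $a'$ in a random plane containing $a$. According as the valuation of $\langle a,a'\rangle$ is $0$, $1$, or larger, we write it as a combination of averaging operators
\[
\sR\sR^*=\frac p{p+1}\,\sA_0+\frac{p-1}{p(p+1)}\,\sA_1+\frac1{p(p+1)}\,\sA_2.
\]
Let $L$ be the space of functions of $a$ modulo $p$. All three operators preserve $L$ and $L^\perp$.

On $L$, the operators $\sA_1$ and $\sA_2$ are the identity, and $\sA_0$ is the average over the complement of a hyperplane in $\mathbb{P}^5(\bF_p)$. The nontrivial singular values of the incidence matrix of points and hyperplanes equal $p^2$, so $\sA_0$ has norm $p^{-3}$ on the functions of mean zero. On these, $\sR\sR^*\leq(1+p^{-2})/(p+1)$.

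On $L^\perp$, we have $\sA_0=0$. The operator $\sA_1$ factors through the projection onto functions of $a$ modulo $p^2$. The lines modulo $p^2$ over a given line modulo $p$ form a torsor for $\bF_p^5$, on which $\sA_1$ is convolution with the uniform measure on the complement of a hyperplane. Its eigenvalues on nontrivial characters are $0$ and $-1/(p-1)$. Thus $\sA_1\leq0$ and $\sR\sR^*\leq1/(p(p+1))$ on $L^\perp$.

For $p\geq3$, the right side of \eqref{eq:radon} is consequently at most
\[
\Big(\frac1{p^2+1}+\frac1{p+1}\Big)\|\varphi\|^2\leq\tfrac7{20}\|\varphi\|^2.
\]
For $p=2$, the functions $(-1)^q$ span $L$, and $\sR^*(-1)^q=(2\varphi_q-1)/3$. Our hypothesis then says that $\sR\varphi\in L^\perp$, so the right side is at most $\frac15(1+\frac46)\|\varphi\|^2=\frac13\|\varphi\|^2$. This proves \eqref{eq:gap}.
\end{proof}

Putting the two factors together, we get our upper bound.

\begin{proposition}\label{prop:upper}
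Let $E$ be an odd simple module. Then $H^2(MC;E)$ has dimension at most one, and it is zero unless $E$ is one of
\[
V_{21},\qquad V_{331},\qquad V_{111}\otimes W_{35},\qquad V_1\otimes W_{27}.
\]
\end{proposition}
\begin{proof}
Let $\xi\neq0$. By Proposition \ref{prop:detect} and \eqref{eq:split}, we have $f_P=g_P\otimes v$ for a nonzero vector $v\in W^{\Lambda_P}$ which determines $\xi$. Choose $\sigma\in\Gamma$ with $\sigma P=P'$, so that $f_{P'}=g_{P'}\otimes\sigma v$. Equation \eqref{eq:residue} then says that the projection of $b_\lambda\,\sigma v$ to $W^{\Lambda_P}$ is $-\frac25v$.

The vector $v$ corresponds to the embedding of $W^*$ in the functions on planes which sends $u$ to the function $\gamma P\mapsto u(\gamma v)$. The preceding condition says that this embedding lands in the eigenspace of $\sT$ with eigenvalue $\mu=-2/(5b_\lambda)$. Since $|b_\lambda|\leq1$, Lemma \ref{lem:finite} leaves only the possibilities
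\[
(b_\lambda,\mu)=(-\tfrac25,1),\quad(-1,\tfrac25),\quad(1,-\tfrac25).
\]
In each case the eigenspace is irreducible, so it determines $W$, and it determines $v$ up to a scalar. Observation \ref{obs:values} supplies $\lambda$.
\end{proof}

By Lemma \ref{lem:lift}, the only simple modules that can occur in $H_2(\cI;\bC)$ are these four and $V_{111}$, and each occurs at most once.

\section{Construction of Classes}

We now show that all five candidates do occur.

\subsection{Cubic relations}

\begin{lemma}\label{lem:cubic}
The modules $V_{331}$, $V_{21}$, and $V_{111}$ occur in $H_2(\cI)$.
\end{lemma}
\begin{proof}
The map $H_2(\cI)\ra\Lambda^2U$ is zero by Lemma \ref{lem:parity}. By Stallings' exact sequence \cite{stallings}, the two-step nilpotent quotient of $\cI$ is therefore rationally free. Its second homology is the degree three part of the free Lie algebra on $U$, so we get an equivariant map
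\[
\Phi\colon H_2(\cI)\ra L_3(U)\subset U^{\otimes3}.
\]
If $x$ lies in the commutator subgroup and commutes with $y$, then $\Phi$ takes their abelian cycle to the bracket of their classes in $\Lambda^2U$ and $U$.

Keep the notation of the proof of Lemma \ref{lem:algebraic}, with $P=P_1$. The push along $c$ has class $u(c)=\omega_P\wedge c$ in $U$, up to a fixed sign. In the unit tangent bundle of a genus two surface, the product of the commutators of the standard generators is $T_\delta^{\pm2}$. Hence $\Phi(A(P,c))$ is a nonzero multiple of
\[
z=\sum_{i=2,3}\big[[u(a_i),u(b_i)],u(c)\big].
\]
We take $c=a_3$.

Put $\alpha'=e_1\wedge e_2\wedge b_3^*$. The functional $\alpha\otimes\alpha'\otimes\alpha$ has weight $(3,3,1)$ and takes the value $2$ on $z$. Among the three algebraic candidates, only $V_{331}$ has this weight, so it occurs in the image of $\Phi$.

Next, $U$ is a symplectic representation, and its moment map is an equivariant symmetric pairing $U\otimes U\ra\Sym^2V_1$. On the nondegenerate subspace $u(P^\perp)$, it is given after rescaling by $u(x)\otimes u(y)\mapsto xy$. Applied to the first two factors of $z$, it gives
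\[
\sum_{i=2,3}\big(cb_i\otimes u(a_i)-ca_i\otimes u(b_i)\big)\in\Sym^2V_1\otimes U.
\]
Identify $U$ with the primitive part of $\Lambda^3V_1$, so that $u(x)=(\omega_P-\frac12\omega)\wedge x$, and apply the contraction $xy\otimes\theta\mapsto x\otimes\iota_y\theta+y\otimes\iota_x\theta$. The result $z'$ lies in $P^\perp\otimes(\Lambda^2P\oplus\Lambda^2P^\perp)\otimes\bQ$, and its first component is $-\frac52\,c\otimes\omega_P$. Thus $z'$ has nonzero image in $\Lambda^3V_1$, but it is not itself an alternating tensor. So it has a nonzero component in each of the two summands of
\[
V_1\otimes\Lambda^2V_1=(V_{111}\oplus V_1)\oplus(V_{21}\oplus V_1).
\]
Since $V_1$ does not occur in $\Sym^2V_1\otimes U$, both $V_{111}$ and $V_{21}$ occur in the image of $\Phi$.
\end{proof}

\subsection{Theta constants}

The two remaining summands come from cup products on $\cT^\circ$. To evaluate them, fix an elliptic curve with homology $P$ and a smooth genus two curve $C$ with homology $P^\perp$. Attach the first to a point $n\in C$, and let $n$ travel along a loop in the class $c$ which avoids the Weierstrass points. These stable curves are not limits of hyperelliptic curves. Letting the smoothing parameter run over a small circle, we obtain a torus in $\cT^\circ$ which represents $A(P,c)$.

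\begin{lemma}\label{lem:even}
The module $V_{111}\otimes W_{35}$ occurs in $H^2(\cI)$.
\end{lemma}
\begin{proof}
The $36$ even theta constants $\vartheta_q$ do not vanish on $\cT^\circ$, so they define classes $[\vartheta_q]\in H^1(\cT^\circ)$. These are fixed by $\Gamma(2)$, and in particular by $-1$, because the factors of automorphy have logarithms on Siegel space. For $\beta\in H^1(\cT)=U^*$, the product $\beta\cup[\vartheta_q]$ is negated by $-1$, so it extends to $\cT$ by Lemma \ref{lem:parity}. This gives $36$ maps $U^*\ra H^2(\cI)$ which are equivariant for $\Gamma(2)$.

As $\beta(T_\delta)=0$, the value of this product on $A(P,c)$ is $\pm m\,\beta(\omega_P\wedge c)$, where $m$ is the order of vanishing of $\vartheta_q$ along $D_P$. Now $m>0$ exactly when $q|_P$ is odd. This holds for six of the $q$ when $P$ is fixed, and for some $P$ when $q$ is fixed. Our maps thus span a space of dimension at least two. The single copy of $V_{111}$ accounts for only one dimension, so $V_{111}\otimes W_{35}$ must occur.
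\end{proof}

\subsection{Bitangents}

\begin{lemma}\label{lem:odd}
The module $V_1\otimes W_{27}$ occurs in $H^2(\cI)$.
\end{lemma}
\begin{proof}
It suffices to find a nonzero $\Gamma(2)$-equivariant map $V_1^*\ra H^2(\cI)$. A point of $\cT^\circ$ is a smooth plane quartic whose $28$ bitangents are labeled by the odd theta characteristics. Choose three distinct ones, with linear equations $l_0$, $l_1$, and $l_2$. Let $B\ra\cT^\circ$ be the branched double cover which orders the two points of tangency $p,p'$ of $l_0$. Distinct bitangents have no point of tangency in common, so the cross ratio
\[
\kappa=\frac{l_1(p)\,l_2(p')}{l_2(p)\,l_1(p')}
\]
is a map $B\ra\bC^*$, and it defines a class $[\kappa]\in H^1(B)$. The marking identifies each Jacobian with the real torus $(H\otimes\bR)/H$, so the divisor $p-p'$ defines a class $\zeta\in H^1(B;H)$.

Exchanging $p$ and $p'$ negates both classes. For $x\in V_1^*$, the product $x(\zeta)\cup[\kappa]$ therefore descends to $\cT^\circ$. The group $\Gamma(2)$ fixes $\kappa$, so this product depends $\Gamma(2)$-equivariantly on $x$. In particular it is negated by $-1$, and it extends to $\cT$.

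We evaluate it on the torus described above. As the smoothing parameter tends to zero, the quartic tends to the image of $C$ under $|K_C+2n|$, and the elliptic tail is contracted to a cusp. The limits of the bitangents are ten lines which miss the cusp and six lines through the cusp, the latter cutting out the divisors $2n+2w$ for the six Weierstrass points $w$ (see \cite{caporasosernesi}). Choose $l_0$ and $l_1$ to tend to two different lines of the second kind, and $l_2$ to a line of the first kind. We can label the points so that $p$ tends to the cusp and $p'$ to a Weierstrass point $w$. This lifts the torus to $B$.

Only the limit of $l_0$ passes through $w$, while the limit of $l_1$, but not that of $l_2$, passes through the cusp. Hence $\kappa$ tends to zero, and it has a nonzero winding number $m$ on the circle $T_\delta$. The component of $p-p'$ in $(P^\perp\otimes\bR)/P^\perp$ tends to the point $n-w$ of the Jacobian of $C$. So if $x$ vanishes on $P$, then $x(\zeta)$ is zero on $T_\delta$ and equals $\pm x(c)$ on the other circle. The value of our class on $A(P,c)$ is thus $\pm m\,x(c)$, which is nonzero for suitable $x$.
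\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
As a representation of $Sp(6,\bZ)$,
\[
H_2(\cI_3;\bQ)\cong V_{331}\oplus V_{21}\oplus V_{111}\oplus (V_{111}\otimes W_{35})\oplus (V_1\otimes W_{27}).
\]
Its dimension is $616+64+14+490+162=1346$, and it is spanned by the handle cycles.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:gaif}, rigidity, and Lemma \ref{lem:parity}, the complexification is a sum of odd simple modules. Lemma \ref{lem:lift} and Proposition \ref{prop:upper} show that only the five listed modules can occur, each at most once. They are self-dual and defined over $\bQ$, and all of them occur by Lemmas \ref{lem:cubic}, \ref{lem:even}, and \ref{lem:odd}. In the proofs of these lemmas, each summand was detected on a handle cycle, which gives the last statement.
\end{proof}

\section{Applications}

We first answer the question of \cite[Section 1.6]{gaif2} about the rational minimal polynomial.

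\begin{corollary}
The minimal polynomial on $H_2(\cI_3;\bQ)$ of the transvection in a primitive vector is $(t-1)^4(t+1)^2$.
\end{corollary}
\begin{proof}
The largest Jordan block on $V_\lambda$ has size $\lambda_1+1$, and the transvection acts on $W_{35}$ and $W_{27}$ as a nontrivial involution.
\end{proof}

We also obtain the second cohomology of every symplectic local system on the moduli space of genus three curves with any level structure.

\begin{corollary}
Let $\Gamma'$ have finite index in $\Gamma$, and let $MC'$ be its preimage in $MC$. Then
\[
H^2(MC';V_\lambda)\cong
\begin{cases}
\bQ&\text{if }\lambda=(0,0,0),\ (2,1,0),\text{ or }(3,3,1),\\
(W_{27})^{\Gamma'}&\text{if }\lambda=(1,0,0),\\
(W_{35})^{\Gamma'}&\text{if }\lambda=(1,1,1),\\
0&\text{otherwise.}
\end{cases}
\]
\end{corollary}
\begin{proof}
By Shapiro's lemma, we must add up $H^2(MC;E)$ over the simple summands $E$ of $V_\lambda\otimes\bC[\Gamma/\Gamma']$. For odd $E$, this group is given by Lemma \ref{lem:lift}, Proposition \ref{prop:upper}, and Theorem \ref{thm:main}. For the other $E$, it equals $H^2(\Gamma;E)$, since $-1$ acts as $-1$ on $H^1(\cI)$ and $H^2(\cI)$.
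\end{proof}

Finally, we return to the setting of \cite{bene}. Let $\cI_{3,1}$ be the Torelli group of a genus three surface with one boundary component.

\begin{theorem}
There is an isomorphism of representations
\[
H_2(\cI_{3,1};\bQ)\cong H_2(\cI_3;\bQ)\oplus(V_{111}\otimes V_1)\oplus V_1,
\]
so this space has dimension $1436$.
\end{theorem}
\begin{proof}
Let $\varpi\colon\cT_*\ra\cT$ be the universal curve and $e$ the Euler class of its vertical tangent bundle. The associated circle bundle over $\cT_*$ is a classifying space for $\cI_{3,1}$. Since $\varpi_*e=-4$, the Leray spectral sequence of $\varpi$ degenerates, and
\[
H^1(\cT_*)=U\oplus V_1,\qquad H^2(\cT_*)=H^2(\cT)\oplus(U\otimes V_1)\oplus\bQ e.
\]
By the Gysin sequence, it remains to show that the kernel of multiplication by $e$ on $H^1(\cT_*)$ is $V_1$. Fiber integration shows that this multiplication is injective on $U$.

For $x\in V_1$, consider $ex\in H^3(\cT_*)$. The upper two graded pieces of this group are $U$ and $H^2(\cT)\otimes V_1$. Neither contains $V_1$, the second because $-1$ acts trivially on it. Thus $ex=\varpi^*y$, where $-4y=\varpi_*(e^2x)$. By a theorem of Looijenga \cite{looijenga}, the tautological classes of codimension two on the universal curve over $\cM_3$ span at most a line. This line contains the nonzero product of $e$ with the first Chern class of the Hodge bundle, and that Chern class vanishes on $\cT$. Hence $e^2=0$ on $\cT_*$, and $ex=0$.
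\end{proof}

In a finite presentation of any group, the number of relations exceeds the number of generators by at least the difference $b_2-b_1$ of the Betti numbers. This difference is $1332$ for $\cI_3$ and $1416$ for $\cI_{3,1}$.

\end{document}
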